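\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mm}{\mathsf{mm}}
\newcommand{\vc}{\mathsf{vc}}
\newcommand{\tp}{\mathsf{tp}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\dig}{\mathsf{dig}}
\newcommand{\msg}{\mathsf{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
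\newcommand{\bj}{\mathbf{j}}
\newcommand{\problembox}[3]{\medskip\noindent\fbox{\begin{minipage}{.96\textwidth}\textsc{#1}\\ {\bf Input:} #2\\ {\bf Task:} #3\end{minipage}}\medskip}

\title{Approximating Vertex Connectivity in One Pass\\ Requires Almost Quadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edge connectivity of an $n$-vertex graph can be approximated to any fixed accuracy in one pass over its edges with $\tO(n)$ bits of memory. For vertex connectivity, the one-pass algorithms of Guha, McGregor and Tench [PODS15] and of Assadi and Shah [SOSA23] use $\tO(nk)$ bits at connectivity $k$. This is known to be necessary for the exact problem. It has remained open whether a constant-factor, or even a polylogarithmic, approximation is possible in near-linear space.

We answer this question in the negative, with a nearly tight bound.
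\begin{itemize}
\item For every $\delta>0$ there is a $\gamma>0$ such that a randomized one-pass $n^{\gamma}$-approximation of vertex connectivity requires $n^{2-\delta}$ bits. This holds for insertion-only streams of simple undirected graphs, and for algorithms that report only a number.
\item More generally, whenever $n\ge k^{1+\delta}$, distinguishing connectivity at least $k$ from connectivity at most $k^{1-\gamma}$ requires $nk^{1-\delta}$ bits. The same bound holds for $s$-$t$ vertex connectivity and for sketching the rank function of a transversal matroid.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{semi-streaming} algorithm~\cite{FKMSZ05} reads the edges of an $n$-vertex graph in arbitrary order while storing $\tO(n)$ bits, where $\tO$ hides polylogarithmic factors. Edge cuts are well understood in this model. One pass suffices to build a cut sparsifier~\cite{BK96,AG09}, and hence to approximate the edge connectivity to any fixed accuracy, however large it is.

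The picture is less complete for the \emph{vertex connectivity} $\kappa(G)$, the least number of vertices whose removal disconnects $G$ or leaves a single vertex. Sparse certificates~\cite{CKT93} decide whether $\kappa(G)\ge k$ in one pass with $\tO(nk)$ bits, and Assadi and Shah~\cite{AS23} obtained the same bound in the presence of edge deletions. When $k$ is large, this is close to the cost of storing the whole graph. Sun and Woodruff~\cite{SW15} proved that $\Omega(nk)$ bits are necessary, but their bound concerns the exact problem.

Edge connectivity also becomes easy only when an error is allowed, so one may hope that approximation removes the factor $k$ here too. Guha, McGregor and Tench~\cite{GMT15} studied the approximate problem, and their algorithm still uses $\tO(nk)$ bits for constant error. This leaves a basic question: \emph{can vertex connectivity be approximated in one pass with near-linear, or at least truly subquadratic, space?} To our knowledge, no constant-factor approximation in space $n^{2-\Omega(1)}$ was known, and even a semi-streaming $2$-approximation had not been ruled out.

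In this paper we show that every $n^{o(1)}$-approximation requires $n^{2-o(1)}$ bits. Thus, up to a factor $n^{o(1)}$, the best one-pass algorithm is the one that stores all edges.

\section{Our Contributions and Methodology}

We prove a streaming lower bound and derive it from a sketching lower bound for bipartite matchings. Throughout, randomized algorithms and protocols must be correct with probability at least $2/3$ on every valid input, and their running time is unrestricted.

\subsection{Our First Result: Vertex Connectivity in Graph Streams}

We consider the following promise problem.

\problembox{$(k,k')$-Gap Vertex Connectivity}{A simple undirected graph $G$ on the vertex set $[n]$, as a stream in which every edge appears once.}{Distinguish the case $\kappa(G)\ge k$ from the case $\kappa(G)\le k'$.}

\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every $\delta\in(0,1)$ there is a $\gamma>0$ such that, for all sufficiently large $k$ and all $n\ge k^{1+\delta}$, every randomized one-pass algorithm for {\sc $(k,k^{1-\gamma})$-Gap Vertex Connectivity} uses at least $nk^{1-\delta}$ bits. The same holds for the vertex connectivity between two fixed non-adjacent vertices.
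\end{restatable}

So a polynomial gap saves at most a factor of about $k^{\delta}$ over the exact algorithm. Taking $k$ as large as possible gives the following.

\begin{corollary}\label{cor:main}
For every $\delta\in(0,1)$ there is a $\gamma>0$ such that, for all sufficiently large $n$, every randomized one-pass $n^{\gamma}$-approximation of global or $s$-$t$ vertex connectivity uses at least $n^{2-\delta}$ bits. In particular, every $n^{o(1)}$-approximation uses $n^{2-o(1)}$ bits.
\end{corollary}

\subsection{Our Second Result: Sketching Matchings of Vertex Subsets}

Theorem~\ref{thm:main} follows by a short reduction from the next problem, in which Alice sends a single message to Bob.

\problembox{$(k,k')$-Subset Matching}{Alice has a bipartite graph $G$ on $n$ vertices. Bob has a set $L$ of left vertices.}{Let $G_L$ consist of the edges of $G$ incident on $L$. Bob must distinguish the case that $G_L$ has a matching of size $k$ from the case that all its matchings have size at most $k'$.}

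The matching number of $G_L$ is the rank of $L$ in the transversal matroid of $G$. Note that Alice's message has to work for just one set $L$, which she does not know.

\begin{restatable}{theorem}{sketchthm}\label{thm:sketch}
For every $\delta\in(0,1)$ there is a $\gamma>0$ such that, for all sufficiently large $k$ and all $n\ge k^{1+\delta}$, every public-coin one-way protocol for {\sc $(k,k^{1-\gamma})$-Subset Matching} sends at least $nk^{1-\delta}$ bits.
\end{restatable}

\noindent{\bf Proof overview for Theorem~\ref{thm:sketch}.}
Let $\GG$ be a vector space of size $N\approx k$. For every base point $x\in\GG$ and direction $z\in\GG$, Alice holds a few random bits. These bits prescribe edges from a left vertex at $x$ to right vertices at points $x+\mu\odot z$, where $\mu$ is a vector of small integers and $\odot$ is the coordinatewise product. Ignoring small powers of $N$, she has $N$ vertices and $N^2$ bits. Bob's set $L$ picks out about $N$ disjoint gadgets, which either all have large matchings or all have small vertex covers. Three things have to be arranged.

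\smallskip\noindent{\it Selecting directions.}
Bob cannot delete Alice's edges, so a vertex of $L$ brings along its edges in many unwanted directions. We split each left vertex into a few copies according to a coloring of the directions. The coloring ensures that almost all unwanted edges end in a polynomially small fraction of the right side (Lemma~\ref{lem:select}). They therefore have a small vertex cover.

\smallskip\noindent{\it Hiding the value.}
Bob only has to estimate a number, so one complete gadget would tell him the answer. We start from two constant-size graphs that have the same local neighborhoods and very different matching numbers. We place their left vertices on lines of an affine space. The two resulting gadgets cannot be told apart without inspecting $q$ lines in general position, for a large constant $q$ (Lemma~\ref{lem:base}). Under Bob's random embedding, such lines correspond to almost independent pairs $(x,z)$. A message of $N^{2-\Omega(1)}$ bits predicts the parity of $q$ such bits with advantage only $N^{-\Omega(q)}$, which is small enough to sum over all gadgets.

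\smallskip\noindent{\it Making the gap polynomial.}
The product of $t=\Theta(\log N)$ independent gadgets has gap $2^{\Omega(t)}$, and each of its lines is described by only $O(t)$ bits. The difficulty is that lines in general position in \emph{one} factor must be in general position in \emph{almost all} coordinates of $\GG$. We achieve this at a cost of $2^{O(t)}$ in size by encoding the product with algebraic-geometry codes (Lemma~\ref{lem:spread}).

\section{Related Work}

Guha, McGregor and Tench~\cite{GMT15} distinguish $\kappa(G)\ge k$ from $\kappa(G)\le(1-\varepsilon)k$ with $\tO(nk/\varepsilon)$ bits, by keeping spanning forests of random induced subgraphs. Assadi and Shah~\cite{AS23} showed that the same approach solves the exact problem with $\tO(nk)$ bits. They also extended the lower bound of~\cite{SW15}, which uses parallel edges, to several passes. For simple graphs, Blikstad, Jiang, Mukhopadhyay and Yingchareonthawornchai~\cite{BJMY25} proved that the exact problem has two-way communication complexity $\widetilde\Theta(n^{3/2})$. Lower bounds for estimating the size of a bipartite matching (see~\cite{AKL17}) transfer to vertex connectivity by attaching a clique to each side. That route gives no superlinear bound for ratio $2$, which the greedy matching algorithm achieves.

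The work closest to ours is that of Assadi, Bernstein, Langley, Lau and Wang~\cite{ABLLW25} on load balancing; see also~\cite{HMT26}. They introduced \emph{matching contractors}. These are bipartite graphs partitioned into matchings such that the left endpoints of each matching have few neighbors through the remaining edges. They constructed contractors with $n^{1+\Omega(\varepsilon^2)}$ edges and contraction $n^{1/4-O(\varepsilon)}$, and deduced a lower bound for algorithms that output an assignment. Our use of a small set that absorbs the unwanted edges comes from their work. We need it at almost quadratic density and for many matchings at once. For this we use a sphere argument in the tradition of Behrend~\cite{Beh46} and of the Ruzsa--Szemer\'edi graphs of~\cite{FLNRRS02,AMS12,GKK12}. Moreover, contractors make it hard to \emph{find} the edges of a matching, whereas most of our proof is about hiding its \emph{size}.

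Graphs with identical local neighborhoods and different matching numbers were constructed by Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20}. Lemma~\ref{lem:twins} is a version of their construction, and we include a proof of the form we need. Our use of hypercontractivity follows the lower bounds for Boolean hidden (hyper)matching~\cite{GKKRW07,VY11}. Masking Bob's input with samples from two distributions is as in Chou, Golovnev, Sudan and Velusamy~\cite{CGSV21}. The multiplicative property of algebraic-geometry codes is the one exploited in~\cite{CC88,CC06}.

\section{Preliminaries}

Logarithms are to base $2$. An $\alpha$-approximation of a quantity $\kappa$ is a number in $[\kappa,\alpha\kappa]$.

\subsection{Graphs and Lifts}

Bipartite graphs have a designated left and right side. We write $\mm(H)$ for the size of a maximum matching of $H$ and $\vc(H)$ for the size of a minimum vertex cover. They are equal for bipartite graphs, by K\H{o}nig's theorem. The \emph{$\varrho$-ball} of a vertex $v$ is the subgraph induced by the vertices within distance $\varrho$ of $v$, rooted at $v$.

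An \emph{$f$-lift} of $H$ is obtained by replacing each vertex by a set of $f$ vertices, called its fiber, and each edge by a perfect matching between the two fibers. An $f$-lift $H'$ satisfies $\mm(H')\ge f\cdot\mm(H)$ and $\vc(H')\le f\cdot\vc(H)$. Paths in $H'$ project to non-backtracking walks in $H$. If $H$ has girth greater than $2\varrho+1$, then its $\varrho$-balls are trees, and the projection maps each $\varrho$-ball of $H'$ isomorphically onto one of $H$.

\subsection{Messages and Parities}

Let $I$ be a finite set. For $J\subseteq I$ and $x\in\{0,1\}^I$, let $\chi_J(x)=(-1)^{\sum_{i\in J}x_i}$.

\begin{proposition}[Hypercontractivity, {\cite[Theorem 9.21]{OD14}}]\label{prop:hyper}
Let $X$ be uniform on $\{0,1\}^I$, let $P=\sum_{|J|\le q}a_J\chi_J$ with real coefficients, and let $s\ge2$. Then $(\E|P(X)|^s)^{1/s}\le(s-1)^{q/2}(\sum_Ja_J^2)^{1/2}$.
\end{proposition}

\begin{definition}
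Let $X$ and $M$ be random variables with finite ranges. We say that $M$ has \emph{leakage at most $s$} about $X$ if $\sum_{\msg}\max_x\Pr[M=\msg\mid X=x]\le2^s$.
\end{definition}

The next lemma is the classical substate argument~\cite{JRS02}.

\begin{lemma}\label{lem:trunc}
If the mutual information of $X$ and $M$ is at most $a$, then there is a function $M'$ of $(X,M)$ with $\Pr[M'\ne M]\le1/100$ and leakage at most $100a+101$ about $X$.
\end{lemma}
\begin{proof}
Let $\iota(x,\msg)=\log\bigl(\Pr[M=\msg\mid X=x]/\Pr[M=\msg]\bigr)$, so $\E\,\iota(X,M)\le a$. The negative part of $\iota(X,M)$ has expectation at most $\max_{0<u\le1}u\log(1/u)<1$. By Markov's inequality, $\iota(X,M)>100(a+1)$ has probability at most $1/100$. Let $M'=\bot$ in this event, and $M'=M$ otherwise. For $\msg\ne\bot$ and every $x$ we have $\Pr[M'=\msg\mid X=x]\le2^{100(a+1)}\Pr[M=\msg]$. The value $\bot$ adds at most $1$ to the sum defining leakage.
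\end{proof}

For a real function $F$ on $\{0,1\}^U$ and a vector $e\in\{0,1\}^U$, let $\partial_eF(x)=F(x)-F(x\oplus e)$. For $\tau\subseteq U$, let $\partial_\tau$ be the composition of the operators $\partial_e$ over the unit vectors $e$ of the elements of $\tau$. We write $\|F\|_1$ for the sum of the absolute values of $F$, and $(F*F')(x)=\sum_yF(x\oplus y)F'(y)$. Then $\|F*F'\|_1\le\|F\|_1\|F'\|_1$ and $F*\partial_eF'=\partial_eF*F'$. If $F$ has a message as an additional argument, then $\partial$ and $*$ act for each message separately, and $\|\cdot\|_1$ also sums over messages.

\begin{lemma}\label{lem:bias}
Let $X$ be uniform on $\{0,1\}^I$ and let $M$ have leakage at most $s$ about $X$, where $s\ge2$. For a fixed $U\subseteq I$, let $\Phi_U$ be the probability mass function of $(M,X_U)$. Now let $U$ be random, omitting each element independently with probability $\eta\in(0,1)$. Independently, let $\tau$ be a random $q$-element subset of $I$ that takes each value with probability at most $\rho$. Then
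\[
\E_{U,\tau}\bigl[\mathbf 1_{\tau\subseteq U}\cdot\|\partial_\tau\Phi_U\|_1\bigr]\le2\,(2/\eta)^q\,s^{q/2}\sqrt\rho .
\]
\end{lemma}
\begin{proof}
Let $f_\msg(x)=\Pr[M=\msg\mid X=x]$. For disjoint fixed sets $U$ and $J$, define
\[
\mathsf{bias}(U,J)=\E_{X_U}\sum_\msg\bigl|\E[f_\msg(X)\chi_J(X)\mid X_U]\bigr|.
\]
Expanding the $q$ differences gives $\|\partial_\tau\Phi_U\|_1=2^q\,\mathsf{bias}(U\setminus\tau,\tau)$ for $\tau\subseteq U$. The probability of a set containing $\tau$ is at most $\eta^{-q}$ times the probability of the same set with $\tau$ removed. So the expectation in the lemma is at most $(2/\eta)^q\,\E_{U,\tau}[\mathbf 1_{\tau\cap U=\emptyset}\,\mathsf{bias}(U,\tau)]$.

Fix $U$ and $X_U$, and take all further expectations over the remaining bits of $X$. For each $\msg$, let $P_\msg=\sum_{J\cap U=\emptyset}\pm\Pr[\tau=J]\,\chi_J$, where the sign is that of $\E[f_\msg\chi_J]$. We must bound $\sum_\msg\E[f_\msg P_\msg]$. The squared coefficients of $P_\msg$ sum to at most $\rho$. Since $\sum_\msg f_\msg=1$, Jensen's inequality and Proposition~\ref{prop:hyper} give
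\[
\sum_\msg\E[f_\msg P_\msg]\le\Bigl(\sum_\msg\E\bigl[f_\msg|P_\msg|^s\bigr]\Bigr)^{1/s}\le\Bigl(\sum_\msg\max_xf_\msg(x)\Bigr)^{1/s}s^{q/2}\sqrt\rho\le2s^{q/2}\sqrt\rho.\qedhere
\]
\end{proof}

\subsection{Function Fields}

\begin{proposition}[Garcia and Stichtenoth~\cite{GS96}]\label{prop:GS}
For every prime $Q$ and integer $m\ge1$, there is a function field with full constant field $\F_{Q^2}$, genus at most $Q^m$, and at least $(Q-1)Q^m$ rational places.
\end{proposition}

Fix a rational place $P_\infty$. For $a\ge0$, let $\cL(a)$ be the vector space of functions that have no pole outside $P_\infty$ and a pole of order at most $a$ at $P_\infty$. It contains the constants, and $\cL(a)\cdot\cL(a')\subseteq\cL(a+a')$. We use the following standard facts, the last of which follows from the Riemann--Roch theorem.

\begin{proposition}[see~{\cite[Chapter 1]{Sti09}}]\label{prop:RR}
The space $\cL(a)$ has dimension at most $a+1$, and each of its nonzero elements has at most $a$ zeros. If the genus is $\mathfrak g$ and $a\ge t+2\mathfrak g-1$, then evaluation at any $t$ distinct rational places other than $P_\infty$ maps $\cL(a)$ onto $\F_{Q^2}^{\,t}$.
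\end{proposition}

\section{From Locally Identical Graphs to Indistinguishable Gadgets}

In this section we build the gadgets of constant size.

\subsection{Two Graphs with the Same Balls}

\begin{lemma}[cf.~\cite{KMNT20}]\label{lem:twins}
For every $\varrho\ge1$ there are bipartite graphs $H_0$ and $H_1$, both of girth greater than $2\varrho+1$, such that:
\begin{enumerate}[(i)]
\item some side-preserving bijection $V(H_0)\to V(H_1)$ maps each vertex to one with an isomorphic $\varrho$-ball, and
\item $\mm(H_1)>|V(H_1)|/3$ and $\vc(H_0)<|V(H_0)|/576$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tp_0(v)$ be the side of $v$. Let $\tp_{i+1}(v)$ consist of the side of $v$ and the multiset of the values $\tp_i(u)$ over the neighbors $u$ of $v$. Note that $\tp_{i+1}(v)$ determines $\tp_i(v)$. Call two graphs \emph{$j$-equivalent} if some bijection between their vertex sets preserves $\tp_j$. We first construct, by induction on $j\ge1$, a $j$-equivalent pair satisfying (ii).

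For $j=1$, let $a=1000$. Let $H_1$ be the disjoint union of $a^2$ edges and one $K_{a,a}$. Let $H_0$ be the disjoint union of $2a$ stars with $a$ leaves each, half of them centered on each side. In both graphs, each side has $a^2$ vertices of degree $1$ and $a$ vertices of degree $a$. The graph $H_1$ has a perfect matching, and $\vc(H_0)=2a=|V(H_0)|/(a+1)$.

Suppose that we have a $j$-equivalent pair, with common maximum degree $D$. For each graph $H$ of the pair, form $H^+$ as follows. Take $c$ disjoint copies of $H$. For each $v\in V(H)$, add $D-\deg(v)$ \emph{hubs} on the side opposite to $v$, each adjacent to all $c$ copies of $v$.

We show by induction on $i\ge0$ that, in $H^+$, the value of $\tp_{i+1}$ at a copy of $v$ and its value at a hub of $v$ are determined by $c$, $D$ and the value $\tp_i(v)$ in $H$. For $i=0$, copies have degree $D$ and hubs have degree $c$. Let $i\ge1$. A copy of $v$ is adjacent to one copy of each neighbor $u$ of $v$ and to $D-\deg(v)$ hubs of $v$. By induction, their values of $\tp_i$ are determined by $\tp_{i-1}(u)$ and $\tp_{i-1}(v)$ respectively. The multiset of these values, and $\deg(v)$, are determined by $\tp_i(v)$. A hub of $v$ is adjacent to $c$ copies of $v$, so the same argument applies to it.

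Hence $H_0^+$ and $H_1^+$ are $(j+1)$-equivalent. Moreover,
\[
c|V(H)|\le|V(H^+)|\le(c+D)|V(H)|,\quad\mm(H^+)\ge c\cdot\mm(H),\quad\vc(H^+)\le c\cdot\vc(H)+D|V(H)|.
\]
So the strict inequalities in (ii) persist when $c$ is large enough.

Now take a $\varrho$-equivalent pair. Both graphs have the same number $m$ of edges. Free groups are residually finite, so there is a finite group $\Gamma$ with elements $g_1,\dots,g_m$ on which no nonempty reduced word of length at most $2\varrho+1$ evaluates to the identity. Lift each graph to the vertex set $V(H)\times\Gamma$: if the $i$-th edge has left endpoint $u$ and right endpoint $v$, then join $(u,x)$ to $(v,xg_i)$ for all $x\in\Gamma$. A cycle in the lift yields a reduced word of the same length that evaluates to the identity. Thus the lifts have girth greater than $2\varrho+1$. Lifting preserves $\tp_\varrho$ and (ii).

Finally, when the $\varrho$-ball of $v$ is a tree, it can be recovered from $\tp_\varrho(v)$ level by level. Indeed, suppose that we know $\tp_i(u)$ for a vertex $u$ at depth $\varrho-i$, and $\tp_{i+1}$ of its parent. Removing one occurrence of the parent's $\tp_{i-1}$ from the multiset in $\tp_i(u)$ leaves the values of $\tp_{i-1}$ at the children of $u$. This proves (i).
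\end{proof}

\subsection{Choice of Constants}

We now fix $\delta\in(0,1)$ and choose the following constants, in this order.
\begin{itemize}
\item Let $\varepsilon=\delta/10$, $q=\lceil2/\varepsilon\rceil$ and $h=\lceil4q/\varepsilon\rceil$.
\item Let $H_0,H_1$ be given by Lemma~\ref{lem:twins} for $\varrho=4q$. Let $p$ be the number of left vertices in each.
\item Let $Q$ be an odd prime, and put $\F=\F_{Q^2}$, $\beta=2\lceil\log Q\rceil$ and $R=(\beta+1)h$. We take $Q$ larger than all degrees in $H_0$ and $H_1$, and so large that
\begin{equation}\label{eq:Q}
\frac{12q}{Q-3}\le\frac{\varepsilon}{4}\qquad\text{and}\qquad9(R+1)\le Q^{\varepsilon}.
\end{equation}
\end{itemize}
In particular, the integers in $[R]$ are distinct nonzero elements of $\F_Q\subseteq\F$. From here on, all constants, including those hidden by $O(\cdot)$, depend only on $\delta$.

\subsection{Placing the Graphs on Lines}

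Let $e_1,\dots,e_p$ be the standard basis of $\F^p$. A \emph{line} is a pair $(y,j)\in\F^p\times[p]$, and its points are $y+ce_j$ for $c\in\F$. Distinct pairs count as distinct lines even if they have the same points.

\begin{definition}
Pairs $(y_1,w_1),\dots,(y_q,w_q)\in\F^p\times\F^p$ are \emph{generic} if the $2q$ vectors $(1,y_r)$ and $(0,w_r)$, $r\in[q]$, are linearly independent in $\F^{1+p}$. When applying this notion to lines, we identify $(y,j)$ with $(y,e_j)$.
\end{definition}

Given positive integers $n_A$ and $n_B$, let $\Sigma=[n_A]\times\F\times[n_B]$ and $E=(\F^p\times[p])\times\Sigma$. A string $Y\in\{0,1\}^E$ \emph{describes} the following bipartite graph. It has $n_A$ left vertices $(y,j,a)$ on each line $(y,j)$, and $n_B$ right vertices $(y,b)$ on each point $y$. It has an edge from $(y,j,a)$ to $(y+ce_j,b)$ whenever $Y((y,j),(a,c,b))=1$. The number of its vertices is $n_*=|\F|^p(pn_A+n_B)$.

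\begin{lemma}\label{lem:base}
There are constants $n_A,n_B$ and distributions $\cD_0,\cD_1$ on $\{0,1\}^E$ such that:
\begin{enumerate}[(i)]
\item every string in the support of $\cD_1$ describes a graph with a matching of size at least $n_*/3$,
\item every string in the support of $\cD_0$ describes a graph with a vertex cover of size at most $n_*/576$, and
\item if a set $T$ of lines contains no $q$ generic lines, then $\cD_0$ and $\cD_1$ have the same marginal on the coordinates $T\times\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta\in\{0,1\}$. A \emph{labeling} $\omega$ of $H_\theta$ consists of a bijection $\mathsf{dir}$ from the left vertices to $[p]$ and a map $\mathsf{port}$ from the edges to $\F$ that is injective on the edges at each left vertex. The two graphs have the same multiset of left degrees, so they have the same number of labelings. Let $n_A$ be this number.

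Define a lift $\widehat H_\theta$ of $H_\theta$ with vertices $(v,y,\omega)$, where $y\in\F^p$ and $\omega$ is a labeling. For each edge $uv$ with left endpoint $u$, join $(u,y,\omega)$ to $(v,\,y+\mathsf{port}(uv)\,e_{\mathsf{dir}(u)},\,\omega)$. Place a left vertex $(u,y,\omega)$ on the line $(y,\mathsf{dir}(u))$, and a right vertex $(v,y,\omega)$ on the point $y$. Each line carries $n_A$ vertices. Each point carries $n_B$ vertices, where $n_B$ is $n_A$ times the number of right vertices of $H_\theta$.

Number the vertices on each line and on each point independently and uniformly at random. Let $\cD_\theta$ be the distribution of the string describing the numbered graph. Statements (i) and (ii) hold because $\widehat H_\theta$ is a lift of $H_\theta$.

For (iii), let $\widehat H_\theta[T]$ be obtained by deleting the left vertices on lines outside $T$.

\begin{claim}\label{clm:short}
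Every path in $\widehat H_\theta[T]$ has fewer than $4q$ edges.
\end{claim}
\begin{proof}
Otherwise there is a path with exactly $2q-1$ left vertices that starts and ends on the left. Let $(y_r,j_r)$ be the line of its $r$-th left vertex, and let $x_r$ be the point of the right vertex that follows it. By the girth bound, the path projects to a path in $H_\theta$. The labeling is constant along the path, so $j_1,\dots,j_{2q-1}$ are distinct.

Consider the span of the $2q$ vectors $(1,y_r)$ and $(0,e_{j_r})$ with $r$ odd. Every $x_r$ lies on a line of odd index, so the span contains $(1,x_r)$. For even $r$, the difference $x_r-x_{r-1}$ is a nonzero multiple of $e_{j_r}$, since the two edges at the $r$-th left vertex have different ports. Hence the span contains $(0,e_{j_r})$ for all $r\in[2q-1]$, as well as $(1,y_1)$. It thus has dimension $2q$, and the $q$ lines of odd index are generic. This contradicts the assumption on $T$.
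\end{proof}

Consider the component of $(v,y,\omega)$ in $\widehat H_\theta[T]$, as a rooted graph whose vertices are marked with their lines and points. By Claim~\ref{clm:short}, it lies in the $4q$-ball of its root. So its isomorphism type is determined by $y$, the side of $v$, the $4q$-ball of $v$ in $H_\theta$, and the restriction of $\omega$ to this ball. If $\omega$ is uniform, then this restriction is uniform among all ways to give the ball distinct directions, and distinct ports at each left vertex.

By Lemma~\ref{lem:twins}(i), each rooted marked type therefore occurs at the same number of vertices in $\widehat H_0[T]$ as in $\widehat H_1[T]$. It follows that each unrooted marked type occurs equally often as a component. Thus there is an isomorphism between $\widehat H_0[T]$ and $\widehat H_1[T]$ that keeps every vertex on its line or point. After the random numbering, the two graphs have the same distribution, which is statement (iii).
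\end{proof}

\section{Tools for Embedding the Gadgets in a Dense Graph}

Let $d$ be a sufficiently large integer, $\GG=\F^d$ and $N=|\GG|$. For $\mu\in[R]^d$ and $z\in\GG$, let $\mu\odot z$ denote the coordinatewise product.

\subsection{Selecting a Direction}

\begin{lemma}\label{lem:select}
There are an integer $K\le N^{\varepsilon}$, colorings $\col_x:\GG\to[K]$ for $x\in\GG$, and sets $S(\mu,z)\subseteq\GG$ for $\mu\in[R]^d$ and $z\in\GG$, such that:
\begin{enumerate}[(i)]
\item $|S(\mu,z)|\le2\exp(-d/Q^4)\,N$, and
\item if $z\ne z'$, $\col_x(z)=\col_x(z')$ and $x+\mu\odot z\notin S(\mu,z)$, then $x+\mu\odot z'\in S(\mu,z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $\GG$ with $\F_Q^D$, where $D=2d$. The entries of $\mu$ lie in $\F_Q$, so $\mu$ acts as a vector in $[R]^D$. For $y\in\F_Q$, let $\overline y$ be its integer representative in $[-(Q-1)/2,(Q-1)/2]$, and use the same notation for vectors. The color $\col_x(z)$ has three parts.
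\begin{itemize}
\item The first part is the number $\|\overline z\|_2^2$. It takes at most $DQ^2$ values.
\item The second part is the color of $z$ in a fixed coloring in which distinct $z,z'$ with $\|\overline z-\overline{z'}\|_2^2\le D$ get different colors. An integer vector of squared length at most $D$ has $\ell_1$-norm at most $D$. There are at most $2^D\binom{2D}{D}\le8^D$ such vectors, including $0$. So a greedy coloring uses at most $8^D$ colors.
\item The third part lists, for all $\ell\in[D]$ and $m\in[R]$, the carry $\overline{x_\ell/m+z_\ell}-\overline{x_\ell/m}-\overline{z_\ell}$. For fixed $x$, $\ell$ and $m$, the carry changes at most once as $\overline{z_\ell}$ increases through its range. So this part takes at most $(R+1)^D$ values.
\end{itemize}
By~\eqref{eq:Q}, the number of colors is at most $DQ^2(8(R+1))^D\le Q^{\varepsilon D}=N^\varepsilon$ when $d$ is large. Writing $y/\mu$ for coordinatewise division in $\F_Q$, define
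\[
S(\mu,z)=\bigl\{y\in\GG:\ |\langle\overline{y/\mu},\overline z\rangle|>D/4\bigr\},
\]
where the inner product is taken over the integers. For uniform $y$, it is a sum of $D$ independent variables with mean $0$ and absolute value at most $Q^2/4$. By Hoeffding's inequality, $y\in S(\mu,z)$ has probability at most $2\exp(-D/(2Q^4))$. This is (i).

For (ii), let $y=x+\mu\odot z$ and $y'=x+\mu\odot z'$. The carries of $z$ and $z'$ agree, so $\overline{y'/\mu}-\overline{y/\mu}=\overline{z'}-\overline z$. The first two parts of the color then give
\[
\langle\overline{y'/\mu},\overline z\rangle-\langle\overline{y/\mu},\overline z\rangle=\langle\overline{z'}-\overline z,\overline z\rangle=-\tfrac12\|\overline{z'}-\overline z\|_2^2<-D/2.
\]
If $y\notin S(\mu,z)$, it follows that $\langle\overline{y'/\mu},\overline z\rangle<-D/4$.
\end{proof}

\subsection{Spreading Genericity over Many Coordinates}

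In the next lemma, the maps $\pi_i$ read off the $t$ factors of a product gadget, and the maps $\psi_\ell$ will be used to embed that gadget in the $d$ coordinates of $\GG$.

\begin{lemma}\label{lem:spread}
There is a constant $C$ such that for every $t\ge1$ there is an $\F$-vector space $V$ of dimension at most $Ct$ with the following property. For every $d\ge Ct$, there are
\begin{itemize}
\item linear maps $\pi_1,\dots,\pi_t$ and $\psi_1,\dots,\psi_d$ from $V$ to $\F^p$, and
\item vectors $w_1(\bj),\dots,w_d(\bj)\in\F^p$, $\mu(\bc)\in[R]^d$ and $\Delta(\bj,\bc)\in V$, for $\bj\in[p]^t$ and $\bc\in\F^t$,
\end{itemize}
that satisfy the conditions below.
\begin{enumerate}[(i)]
\item The map $(\pi_1,\dots,\pi_t):V\to(\F^p)^t$ is onto, and $\pi_i(\Delta(\bj,\bc))=c_ie_{j_i}$ for all $i\in[t]$.
\item $\psi_\ell(\Delta(\bj,\bc))=\mu_\ell(\bc)\,w_\ell(\bj)$ for all $\ell\in[d]$.
\item Let $(v^1,\bj^1),\dots,(v^q,\bj^q)\in V\times[p]^t$. If the lines $(\pi_i(v^r),j^r_i)$, $r\in[q]$, are generic for some $i\in[t]$, then the pairs $(\psi_\ell(v^r),w_\ell(\bj^r))$, $r\in[q]$, are generic for at least $(1-\varepsilon)d$ indices $\ell$.
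\end{enumerate}
\end{lemma}
\begin{proof}
Let $m\ge1$ be the least integer with $Q^m\ge t$, and let $a=3Q^m=O(t)$. In the function field of Proposition~\ref{prop:GS}, choose distinct rational places $P_\infty,P_1,\dots,P_t$ and a set $\cP$ of $(Q-3)Q^m$ further rational places. By Proposition~\ref{prop:RR}, for all $\bc$ and $\bj$ we can fix $f_\bc\in\cL(a)$ and $F_\bj\in\cL(a)^p$ with
\[
f_\bc(P_i)=c_i\quad\text{and}\quad F_\bj(P_i)=e_{j_i}\qquad\text{for all }i\in[t].
\]

The values $f_\bc(P)$ range over all of $\F$, whereas $\mu(\bc)$ must have small entries. We therefore split field elements into binary digits. Multiplying an $\F_Q$-basis of $\F$ by powers of $2$ gives nonzero $\xi_1,\dots,\xi_\beta\in\F$ such that every element of $\F$ is a subset sum of them. Put $\xi_0=0$. For every $c\in\F$, fix digits $\dig_b(c)\in\{0,1\}$ with $\dig_0(c)=1$ and $c=\sum_{b=0}^\beta\dig_b(c)\,\xi_b$.

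Let $V$ be the space of tuples $v=(F,(y_{P,b}))$, where $F\in\cL(2a)^p$ and $y_{P,b}\in\F^p$ for $P\in\cP$ and $0\le b\le\beta$, subject to
\begin{equation}\label{eq:V}
F(P)=\sum_{b=0}^{\beta}\xi_b\,y_{P,b}\qquad\text{for all }P\in\cP.
\end{equation}
Its dimension is $O(t)$. Define $\pi_i(v)=F(P_i)$ and
\[
\Delta(\bj,\bc)=\Bigl(f_\bc F_\bj,\ \bigl(\dig_b(f_\bc(P))\,F_\bj(P)\bigr)_{P,b}\Bigr).
\]
This tuple satisfies~\eqref{eq:V}. Every $F\in\cL(2a)^p$ extends to an element of $V$, so (i) follows from Proposition~\ref{prop:RR} and the choice of $f_\bc$ and $F_\bj$.

For $P\in\cP$ and $\lambda=(\lambda_0,\dots,\lambda_\beta)\in[h]^{\beta+1}$, define
\[
\psi_{P,\lambda}(v)=\sum_b\lambda_by_{P,b},\qquad w_{P,\lambda}(\bj)=F_\bj(P),\qquad\mu_{P,\lambda}(\bc)=\sum_b\lambda_b\,\dig_b(f_\bc(P))\in[R].
\]
There are $\Lambda=|\cP|h^{\beta+1}=O(t)$ pairs $(P,\lambda)$, and we choose $C$ so that $\Lambda\le Ct\le d$. Assign a pair to each $\ell\in[d]$, using every pair at most $\lceil d/\Lambda\rceil\le2d/\Lambda$ times. Let $\psi_\ell$, $w_\ell$ and $\mu_\ell$ be those of the assigned pair. Then (ii) holds by definition.

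For (iii), write $v^r=(F^r,(y^r_{P,b}))$. Consider the matrix of functions whose $2q$ columns are $(1,F^r)$ and $(0,F_{\bj^r})$, $r\in[q]$. By assumption, some $2q\times2q$ minor is nonzero at $P_i$. This minor is a nonzero element of $\cL(4qa)$, so it has at most $12qQ^m$ zeros. By~\eqref{eq:Q}, it vanishes on at most an $\varepsilon/4$ fraction of $\cP$.

Fix a place $P\in\cP$ at which it does not vanish. Take the same minor of the matrix with columns $(1,\sum_b\lambda_by^r_{P,b})$ and $(0,F_{\bj^r}(P))$. This is a polynomial of degree at most $q$ in $\lambda$. By~\eqref{eq:V}, it is nonzero at $\lambda=(\xi_0,\dots,\xi_\beta)$. By the Schwartz--Zippel lemma, it vanishes on at most a $q/h\le\varepsilon/4$ fraction of $[h]^{\beta+1}$.

Thus genericity fails for at most $\varepsilon\Lambda/2$ pairs $(P,\lambda)$, and so for at most $\varepsilon d$ indices $\ell$.
\end{proof}

\section{From Gadgets to {\sc Subset Matching}}

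Let $t$ be sufficiently large, and let $d\ge C't$. Here the constant $C'\ge C$ is chosen so that
\begin{equation}\label{eq:d}
2\,(p|\F|)^t\exp(-d/Q^4)\le12^{-t}.
\end{equation}
We use the objects given by Lemmas~\ref{lem:base}, \ref{lem:select} and~\ref{lem:spread}, and we set
\[
W=N\,|V|\,(pn_A+n_B)^t.
\]

\subsection{The Hard Distribution}\label{sec:dist}

A \emph{slot} is an element $u=(v,\bj)$ of $\cU=V\times[p]^t$. Its \emph{$i$-th line} is $u^{(i)}=(\pi_i(v),j_i)$. A \emph{symbol} is a string in $\{0,1\}^{[t]\times\Sigma}$. A symbol \emph{accepts} a triple $(\ba,\bc,\bb)\in[n_A]^t\times\F^t\times[n_B]^t$ if its bit at $(i,(a_i,c_i,b_i))$ is $1$ for every $i\in[t]$.

\paragraph{Alice's graph.}
A \emph{position} is a triple $(u,x,z)\in\cU\times\GG\times\GG$. Alice has an independent uniform symbol $X(u,x,z)$ for each position. We regard $X$ as a uniform string in $\{0,1\}^I$, where $I=\cU\times\GG^2\times[t]\times\Sigma$. It defines a graph $G(X)$ as follows.
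\begin{itemize}
\item The left vertices are the tuples $(u,x,o,\nu,\ba)$ with $u\in\cU$, $x\in\GG$, a color $o\in[K]$, a symbol $\nu$ called the \emph{mask}, and $\ba\in[n_A]^t$.
\item The right vertices are the tuples $(v,x,\bb)\in V\times\GG\times[n_B]^t$.
\item For every position $(u,x,z)$ with $u=(v,\bj)$, every mask $\nu$, and every triple $(\ba,\bc,\bb)$ accepted by $X(u,x,z)\oplus\nu$, there is an edge between
\begin{equation}\label{eq:edge}
\bigl(u,\,x,\,\col_x(z),\,\nu,\,\ba\bigr)\qquad\text{and}\qquad\bigl(v+\Delta(\bj,\bc),\ x+\mu(\bc)\odot z,\ \bb\bigr).
\end{equation}
We say that this edge \emph{arises from the direction $z$}.
\end{itemize}
The number of vertices is $n_0\le W(K2^{t|\Sigma|}+1)$.

\paragraph{Bob's set.}
Let $\theta\in\{0,1\}$. All random choices below are independent of each other and of $X$.
\begin{enumerate}
\item Choose uniform $\sigma_1,\dots,\sigma_d\in\F^p$. With the standard bilinear form on $\F^p$, define
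\[
\varphi(v)=\bigl(\langle\sigma_\ell,\psi_\ell(v)\rangle\bigr)_{\ell\in[d]}\in\GG,\qquad z(\bj)=\bigl(\langle\sigma_\ell,w_\ell(\bj)\rangle\bigr)_{\ell\in[d]}\in\GG.
\]
By Lemma~\ref{lem:spread}(ii),
\begin{equation}\label{eq:phi}
\varphi(v+\Delta(\bj,\bc))=\varphi(v)+\mu(\bc)\odot z(\bj).
\end{equation}
\item For $g\in\GG$ and a slot $u=(v,\bj)$, let $\mathsf{pos}(g,u)=(u,\,g+\varphi(v),\,z(\bj))$. These positions are pairwise distinct. Let $I_g\subseteq I$ be the set of bits at the positions $\mathsf{pos}(g,u)$, $u\in\cU$. Its size is $m=|\cU|\,t\,|\Sigma|=2^{O(t)}$.
\item Choose $U\subseteq I$ by omitting each bit independently with probability $\eta=1/(100m)$. Call $g$ \emph{active} if $I_g\subseteq U$.
\item For each active $g$ and each $i\in[t]$, draw $Y_{g,i}$ from $\cD_\theta$. For a slot $u$, let $Y_g(u)$ be the symbol whose bit at $(i,\varsigma)\in[t]\times\Sigma$ is $Y_{g,i}(u^{(i)},\varsigma)$. Put
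\[
\nu(g,u)=X(\mathsf{pos}(g,u))\oplus Y_g(u).
\]
\item For each active $g$, each slot $u=(v,\bj)$ and each $\ba\in[n_A]^t$, add to $L$ the left vertex
\[
\bigl(u,\,x,\,\col_x(z(\bj)),\,\nu(g,u),\,\ba\bigr),\qquad\text{where }x=g+\varphi(v).
\]
\end{enumerate}

\subsection{The Gap}

\begin{lemma}\label{lem:gap}
If $\theta=1$, then $\mm(G(X)_L)\ge3^{-t}W/2$ with probability at least $0.98$. If $\theta=0$, then always $\mm(G(X)_L)\le3\cdot12^{-t}W$.
\end{lemma}
\begin{proof}
Consider an edge at a vertex of $L$ with slot $(v,\bj)$. Call it \emph{planted} if it arises from the direction $z(\bj)$, and \emph{stray} otherwise.

\begin{claim}\label{clm:planted}
The planted edges form vertex-disjoint graphs $G_g$, one for each active $g$. If $\theta=1$, then $\mm(G_g)\ge3^{-t}W/N$. If $\theta=0$, then $\vc(G_g)\le12^{-t}W/N$.
\end{claim}
\begin{proof}
Write $[v,\bj,\ba]_g$ for the vertex added to $L$ for $g$, $(v,\bj)$ and $\ba$. Write $[v,\bb]_g$ for the right vertex $(v,g+\varphi(v),\bb)$. Different names denote different vertices. By~\eqref{eq:edge} and~\eqref{eq:phi}, the planted edges are exactly those joining $[v,\bj,\ba]_g$ to $[v+\Delta(\bj,\bc),\bb]_g$, where $Y_g(v,\bj)$ accepts $(\ba,\bc,\bb)$. Let $G_g$ be the graph they form on the vertices with subscript $g$.

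Let $\Pi$ be the product of the $t$ graphs described by $Y_{g,1},\dots,Y_{g,t}$. That is, its left vertices are the $t$-tuples of left vertices, its right vertices are the $t$-tuples of right vertices, and two tuples are adjacent if they are adjacent in every factor. Map $G_g$ to $\Pi$ by
\[
[v,\bj,\ba]_g\mapsto\bigl((\pi_i(v),j_i,a_i)\bigr)_{i\in[t]},\qquad[v,\bb]_g\mapsto\bigl((\pi_i(v),b_i)\bigr)_{i\in[t]}.
\]
By Lemma~\ref{lem:spread}(i), edges are mapped to edges, and every fiber has size $f=|V|\,|\F|^{-pt}$. An edge of $\Pi$ determines $\bj$ and $\bc$, and its preimage is the perfect matching $v\mapsto v+\Delta(\bj,\bc)$ between two fibers. So $G_g$ is an $f$-lift of $\Pi$. Note that $fn_*^t=W/N$.

If $\theta=1$, then the product of maximum matchings of the factors is a matching in $\Pi$ of size at least $(n_*/3)^t$. If $\theta=0$, then fix in each factor a vertex cover of size at most $n_*/576$. Every edge of $\Pi$ has an endpoint with at least $t/2$ of its coordinates in these covers. The number of such tuples is at most $2^t\,576^{-t/2}n_*^t=12^{-t}n_*^t$. Multiplying by $f$ gives both bounds.
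\end{proof}

\begin{claim}\label{clm:stray}
The stray edges have a vertex cover of size at most $2\cdot12^{-t}W$.
\end{claim}
\begin{proof}
Take every right vertex whose $\GG$-coordinate lies in $S(\mu(\bc),z(\bj))$ for some $\bc$ and $\bj$. There are at most $W$ right vertices. By Lemma~\ref{lem:select}(i) and~\eqref{eq:d}, we have taken at most a $12^{-t}$ fraction of them.

Also take every vertex of $L$, with slot $u=(v,\bj)$ and $\GG$-coordinate $x$, for which $x+\mu(\bc)\odot z(\bj)\in S(\mu(\bc),z(\bj))$ for some $\bc$. A vertex of $L$ is determined by $(u,x,\ba)$, and there are at most $W$ such triples. For each $u$, at most a $12^{-t}$ fraction of all $x$ qualify. So we have taken at most $12^{-t}W$ left vertices.

A stray edge at such a vertex of $L$ arises from a direction $z'\ne z(\bj)$ with $\col_x(z')=\col_x(z(\bj))$. Its right endpoint has $\GG$-coordinate $x+\mu(\bc)\odot z'$ for some $\bc$. By Lemma~\ref{lem:select}(ii), if its left endpoint was not taken, then its right endpoint was.
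\end{proof}

Each $g$ is inactive with probability at most $m\eta=1/100$. By Markov's inequality, at least $N/2$ elements are active with probability at least $0.98$. The bound for $\theta=1$ now follows from Claim~\ref{clm:planted}. The bound for $\theta=0$ follows by combining the vertex covers of the two claims.
\end{proof}

\subsection{Short Messages Do Not Reveal the Gap}

\begin{lemma}\label{lem:hide}
Let $M$ have leakage at most $s=N^{2-4\varepsilon}$ about $X$. Suppose that the distribution of $(X,M)$ does not depend on $\theta$, and that $(X,M)$ is independent of the random choices $\sigma$, $U$ and $Y_{g,i}$. Then the distributions of $(M,L)$ for $\theta=0$ and for $\theta=1$ have total variation distance at most $2^{O(t)}/N$.
\end{lemma}
\begin{proof}
Fix $\sigma$ and $U$ for the moment. For active $g$ and $i\in[t]$, define an $\F_2$-linear map $\iota_{g,i}:\{0,1\}^E\to\{0,1\}^U$ as follows. For each slot $u$ and each $\varsigma\in\Sigma$, the bit of $\iota_{g,i}(Y)$ at $(\mathsf{pos}(g,u),i,\varsigma)$ is $Y(u^{(i)},\varsigma)$. All its other bits are $0$.

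Let $Z=\bigoplus_{g,i}\iota_{g,i}(Y_{g,i})$. All masks $\nu(g,u)$ can be read from $X_U\oplus Z$, so $L$ is a function of $\sigma$, $U$ and $X_U\oplus Z$. Let $\Psi_\theta$ be the probability mass function of $(M,X_U\oplus Z)$. It suffices to prove that $\E_{\sigma,U}\|\Psi_1-\Psi_0\|_1\le2^{O(t)}/N$.

Let $\Phi_U$ be as in Lemma~\ref{lem:bias}. For a signed measure $F$ on $\{0,1\}^E$, write $\iota_{g,i}F$ for its image under $\iota_{g,i}$. Then $\Psi_\theta$ is the convolution of $\Phi_U$ with all the measures $\iota_{g,i}\cD_\theta$. Convolving with a probability measure does not increase $\|\cdot\|_1$. Changing one factor at a time therefore gives
\begin{equation}\label{eq:hybrid}
\|\Psi_1-\Psi_0\|_1\le\sum_{g\text{ active}}\ \sum_{i\in[t]}\bigl\|\Phi_U*\iota_{g,i}(\cD_1-\cD_0)\bigr\|_1 .
\end{equation}

An \emph{$i$-test} is a tuple $A=((u_1,\varsigma_1),\dots,(u_q,\varsigma_q))\in(\cU\times\Sigma)^q$ such that the lines $u_1^{(i)},\dots,u_q^{(i)}$ are generic. In particular, its slots are distinct. For any $g\in\GG$, it defines the set of $q$ bits
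\[
\tau(g,i,A)=\{(\mathsf{pos}(g,u_r),\,i,\,\varsigma_r):r\in[q]\}\subseteq I_g .
\]

\begin{claim}\label{clm:tests}
For every active $g$ and every $i\in[t]$,
\[
\bigl\|\Phi_U*\iota_{g,i}(\cD_1-\cD_0)\bigr\|_1\le2^{|E|+1}\sum_{i\text{-tests }A}\|\partial_{\tau(g,i,A)}\Phi_U\|_1 .
\]
\end{claim}
\begin{proof}
Write $\iota=\iota_{g,i}$. For $J\subseteq E$, let $F_J=2^{-|E|}\chi_J$, so that $\|F_J\|_1=1$. The Fourier expansion gives $\cD_1-\cD_0=\sum_Ja_JF_J$, where $a_J=\E_{\cD_1}\chi_J-\E_{\cD_0}\chi_J$ has absolute value at most $2$.

Suppose that $a_J\ne0$. By Lemma~\ref{lem:base}(iii), the set $J$ contains $q$ coordinates whose lines are generic. Let $b_1,\dots,b_q\in\{0,1\}^E$ be their unit vectors. Then $F_J=2^{-q}\partial_{b_1}\cdots\partial_{b_q}F_J$, and hence
\[
\|\Phi_U*\iota F_J\|_1=2^{-q}\bigl\|(\partial_{\iota(b_1)}\cdots\partial_{\iota(b_q)}\Phi_U)*\iota F_J\bigr\|_1\le\|\partial_{\iota(b_1)}\cdots\partial_{\iota(b_q)}\Phi_U\|_1 .
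\]
For any function $F$ we have $\partial_{e\oplus e'}F(x)=\partial_eF(x)+\partial_{e'}F(x\oplus e)$. So the last norm is at most the sum of $\|\partial_\tau\Phi_U\|_1$ over all ways to form $\tau$ by picking one bit from the support of each $\iota(b_r)$. A bit in the support of $\iota(b_r)$ belongs to a slot whose $i$-th line is the line of $b_r$. These sets $\tau$ are thus of the form $\tau(g,i,A)$ for distinct $i$-tests $A$. Summing over the at most $2^{|E|}$ sets $J$ gives the claim.
\end{proof}

\begin{claim}\label{clm:entropy}
Fix $i$ and an $i$-test $A$. If $g\in\GG$ and $\sigma$ are uniform and independent, then $\tau(g,i,A)$ takes each value with probability at most $N^{-2q(1-\varepsilon)}$.
\end{claim}
\begin{proof}
Let $u_r=(v^r,\bj^r)$ be the slots of $A$. They are distinct, so $\tau(g,i,A)$ determines $g+\varphi(v^r)$ and $z(\bj^r)$ for every $r$. The $\ell$-th coordinates of these $2q$ vectors are the inner products of the uniform vector $(g_\ell,\sigma_\ell)\in\F^{1+p}$ with $(1,\psi_\ell(v^r))$ and $(0,w_\ell(\bj^r))$. By Lemma~\ref{lem:spread}(iii), they are uniform in $\F^{2q}$ for at least $(1-\varepsilon)d$ indices $\ell$. Different indices $\ell$ are independent.
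\end{proof}

If $g$ is active, then $\tau(g,i,A)\subseteq U$. We combine~\eqref{eq:hybrid} with Claim~\ref{clm:tests}, and write the sum over $g$ as $N$ times an expectation. This yields
\[
\E_{\sigma,U}\|\Psi_1-\Psi_0\|_1\le2^{|E|+1}N\sum_{i,A}\E_{g,\sigma,U}\bigl[\mathbf 1_{\tau(g,i,A)\subseteq U}\,\|\partial_{\tau(g,i,A)}\Phi_U\|_1\bigr].
\]
There are at most $m^q$ pairs $(i,A)$, and each $\tau(g,i,A)$ is independent of $U$. By Lemma~\ref{lem:bias} and Claim~\ref{clm:entropy}, the right-hand side is at most
\[
2^{|E|+2}\,N\,m^q\,(200m)^q\,N^{q(1-2\varepsilon)}\,N^{-q(1-\varepsilon)}=2^{O(t)}N^{1-q\varepsilon}\le2^{O(t)}/N .
\]
Here we used that $|E|$ and $q$ are constants, that $m=2^{O(t)}$, and that $q\varepsilon\ge2$.
\end{proof}

\subsection{Putting the Pieces Together}

\sketchthm*

\begin{proof}
\noindent{\bf Parameters.}
Let $\gamma>0$ be a sufficiently small constant and $t=\lfloor\gamma\log k\rfloor$. This fixes $V$. Let $d$ be the least integer for which $W\ge2\cdot3^tk$. Then $W<2|\F|\,3^tk$, and $N$ is within a factor $2^{O(t)}=k^{O(\gamma)}$ of $k$. For small enough $\gamma$ and large enough $k$, we therefore have
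\[
k^{1-\varepsilon}\le N\le k^{1+\varepsilon},\qquad d\ge C't,\qquad n_0\le k^{1+3\varepsilon},\qquad s=N^{2-4\varepsilon}\ge k^{2-6\varepsilon},
\]
and the distance in Lemma~\ref{lem:hide} is at most $0.1$. In Lemma~\ref{lem:gap}, the bound for $\theta=1$ is at least $k$. The bound for $\theta=0$ is at most $6|\F|\,4^{-t}k\le24|\F|\,k^{1-2\gamma}\le k^{1-\gamma}$.

\smallskip\noindent{\bf The instance.}
Let $B=\lfloor n/n_0\rfloor\ge n/(2k^{1+3\varepsilon})$. Give Alice the disjoint union of $G(X^1),\dots,G(X^B)$, for independent uniform strings $X^1,\dots,X^B$, padded with isolated vertices. Suppose that a correct protocol sends at most $Bs/200$ bits. Let $M$ consist of the message and the public coins. Only finitely many deterministic protocols have this cost, so we may assume that $M$ has a finite range.

The strings $X^b$ and the coins are mutually independent. So the sum over $b$ of the mutual information of $X^b$ and $M$ is at most the length of the message. Fix an index $b$ for which this information is at most $s/200$. Give Bob the set $L$ of Section~\ref{sec:dist} inside $G(X^b)$.

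\smallskip\noindent{\bf The contradiction.}
By Lemma~\ref{lem:gap}, Bob reports a large matching with probability at least $0.98\cdot2/3>0.65$ if $\theta=1$, and with probability at most $1/3$ if $\theta=0$. His answer is a function of $(M,L)$. Hence the two distributions of $(M,L)$ have total variation distance more than $0.3$.

On the other hand, Lemma~\ref{lem:trunc} gives a function $M'$ of $(X^b,M)$ with $\Pr[M'\ne M]\le0.01$ and leakage at most $s/2+101\le s$ about $X^b$. By Lemma~\ref{lem:hide}, the two distributions of $(M',L)$ have distance at most $0.1$. So those of $(M,L)$ have distance at most $0.12$, which is a contradiction.

Every correct protocol thus sends more than $Bs/200\ge nk^{1-9\varepsilon}/400\ge nk^{1-\delta}$ bits.
\end{proof}

\section{From {\sc Subset Matching} to Vertex Connectivity}

\mainthm*

\begin{proof}
Let $\gamma$ be given by Theorem~\ref{thm:sketch} for $\delta/2$. For large $k$, we have $n-2k\ge n/2\ge k^{1+\delta/2}$. Let $(G,L)$ be an instance of {\sc $(k,k^{1-\gamma})$-Subset Matching} on $n-2k$ vertices. Form $G'$ from $G$ by adding two disjoint cliques $K_1$ and $K_2$, each on $k$ new vertices. Join every vertex of $K_1$ to every vertex of $L$, and every vertex of $K_2$ to every vertex of $V(G)\setminus L$. The graph $G'$ is simple. The edges between $K_1\cup L$ and its complement are exactly those of $G_L$. Fix $s\in K_1$ and $t\in K_2$, and note that they are non-adjacent.

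Suppose that $\mm(G_L)\ge k$, and delete fewer than $k$ vertices from $G'$. Each clique retains a vertex. So the remainder of $K_1\cup L$ is connected, and so is the remainder of its complement. Some edge of the matching survives and joins the two. Hence $\kappa(G')\ge k$, and the $s$-$t$ vertex connectivity is at least $k$ as well.

Suppose that $\mm(G_L)\le k^{1-\gamma}$. By K\H{o}nig's theorem, $G_L$ has a vertex cover of size at most $k^{1-\gamma}$. This cover separates $s$ from $t$ in $G'$. So both the global and the $s$-$t$ vertex connectivity are at most $k^{1-\gamma}$.

Given a one-pass algorithm, Alice runs it on the edges of $G$ and sends its memory to Bob. Bob continues the run on the new edges, which depend only on $L$. By Theorem~\ref{thm:sketch}, the memory has at least $(n/2)\,k^{1-\delta/2}\ge nk^{1-\delta}$ bits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
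Apply Theorem~\ref{thm:main} with $\delta/3$, and let $\gamma'$ be the resulting constant. Take $k=\lfloor n^{1/(1+\delta/3)}\rfloor$, which is at least $n^{1-\delta/3}$ for large $n$. Since $k^{\gamma'}>n^{\gamma'/2}$, an $n^{\gamma'/2}$-approximation solves the gap problem. It therefore uses at least $nk^{1-\delta/3}\ge n^{2-\delta}$ bits.
\end{proof}

\section{Concluding Remarks and Discussion}

We have shown that one-pass approximation of vertex connectivity, even within a small polynomial factor, costs almost as much space as the exact problem. The bound holds for one-way communication. It therefore also rules out every summary of $n^{2-\Omega(1)}$ bits, whether a subgraph or not, from which vertex connectivity can be $n^{o(1)}$-approximated after further edges are added. Cut sparsifiers provide such a summary, of near-linear size, for edge connectivity.

Several questions remain.
\begin{itemize}
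\item Our constant $\gamma$ is very small as a function of $\delta$, and we have not tried to optimize it. What is the infimum of the exponents $\gamma$ for which a one-pass semi-streaming $n^\gamma$-approximation exists? Corollary~\ref{cor:main} shows that it is positive.
\item Our instances become easy with a second pass, because $L$ is then known and a greedy matching of $G_L$ can be computed. Is there a constant-factor semi-streaming approximation for all graphs in two passes, or in any constant number of passes?
\item Theorem~\ref{thm:main} loses a factor $k^\delta$ and assumes $n\ge k^{1+\delta}$. For a fixed approximation ratio, can the loss be made polylogarithmic? How much space is needed when $k=\Theta(n)$?
\end{itemize}

\end{document}
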